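\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{letteredtheorem}{Theorem}
\renewcommand{\theletteredtheorem}{\Alph{letteredtheorem}}

\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\Ohat}{\widehat{\Omega}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Circle domains with symmetry]{Circle domains with symmetry and in arbitrary Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Riemann surface, of finite or infinite genus and with any set of ends, is conformally equivalent to a circle domain in a complete surface of constant curvature, with each planar end represented by a point or a geometric disc. Unless the surface is planar, this can be done so that all of its conformal automorphisms extend to isometries. For a plane domain, any finitely generated group of conformal automorphisms can be made into a M\"obius group by a conformal map onto a circle domain. For countably many ends these statements follow from the uniqueness theorem of He and Schramm. In general uniqueness fails. We start from the recently announced solution of Koebe's conjecture in the sphere and construct the symmetry. Infinitely generated groups are treated under a uniform separation condition.
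\end{abstract}

\maketitle

\section{Introduction}

A domain in the Riemann sphere $\Chat$ is a \emph{circle domain} if each component of its complement is a closed round disc or a point. Koebe conjectured in 1908 that every domain in $\Chat$ is conformally equivalent to a circle domain, and he proved this for finite connectivity. He and Schramm settled the countably connected case.

\begin{letteredtheorem}[{\cite[Theorem 0.1]{HS}}]\label{T: HS1}
A domain in $\Chat$ with at most countably many complementary components is conformally equivalent to a circle domain. This circle domain is unique up to M\"obius maps, and each of its conformal automorphisms is the restriction of a M\"obius map.
\end{letteredtheorem}

The last clause is what carries the theory beyond the sphere. If Theorem~\ref{T: HS1} is applied to a planar covering surface, the deck transformations become M\"obius maps, and the circles descend to the quotient. To state the outcome, give a Riemann surface $S$ a complete conformal metric of constant curvature. A \emph{closed geometric disc} in $S$ is a closed ball whose radius is positive and less than the injectivity radius at its center. A \emph{circle domain in $S$} is a connected open set whose complementary components are points and closed geometric discs.

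\begin{letteredtheorem}[{\cite[Theorem 0.2]{HS}}]\label{T: HS2}
An open Riemann surface of finite genus with at most countably many ends is conformally equivalent to a circle domain in a compact Riemann surface, uniquely up to conformal isomorphism.
\end{letteredtheorem}

Crane's construction of intrinsic circle domains \cite{Cr} also rests on the last clause of Theorem~\ref{T: HS1}, applied to a covering surface.

Koebe's conjecture was later proved for several classes of uncountably connected domains; see \cite{HS2, S} and the survey \cite{N}. A solution in full has now been announced by OpenAI, in a preprint accompanied by a Lean formalization.

\begin{letteredtheorem}[{\cite[Theorem 1.1]{OAI}}]\label{T: OAI}
Every domain in $\Chat$ is conformally equivalent to a circle domain.
\end{letteredtheorem}

Our results depend on Theorem~\ref{T: OAI}. We use only its statement, once, in \S\ref{S: existence}.

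In this generality the other two assertions of Theorem~\ref{T: HS1} are false. For example, let $E$ be a Cantor set of positive area in the right half-plane. Let $w$ be a quasiconformal map with Beltrami coefficient $1/2$ on $E$ and $0$ elsewhere. The complement of $w(E\cup -E)$ is a circle domain, and $z\mapsto w(-w^{-1}(z))$ is a conformal automorphism of it which is not M\"obius. (See \cite{NY} for more on non-uniqueness.) So Theorem~\ref{T: OAI}, applied to a covering surface, gives a map that need not descend. In this paper we construct maps that do. Our first result removes both hypotheses from the existence part of Theorem~\ref{T: HS2}.

All Riemann surfaces are assumed connected. An end of a Riemann surface $X$ is \emph{planar} if it has a neighborhood of genus zero. Only such an end can be represented by a point or a disc in a larger surface. If $O$ is a set of planar ends that is open in the space of ends, then $X\cup O$ is a topological surface. We say that an embedding $\varphi:X\to S$ \emph{fills} $O$ if $\varphi^{-1}$ extends to a proper continuous map of $S$ onto $X\cup O$ whose fibers over $O$ are the components of $S\setminus\varphi(X)$.

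\begin{theorem}\label{T: surfaces}
Every Riemann surface $X$ has a conformal embedding $\varphi$ onto a circle domain in a Riemann surface $S$, filling all the planar ends of $X$. If $X$ has finite genus then $S$ is compact and has the same genus. If $X$ is not planar then $(S,\varphi)$ can be chosen so that every conformal automorphism of $X$ extends to an isometry of $S$.
\end{theorem}

In the planar case the natural symmetries are M\"obius maps. Let $G$ be a group of conformal automorphisms of a domain $\Omega\subset\Chat$. A \emph{circle model} for $(\Omega,G)$ is a conformal map $f$ of $\Omega$ onto a circle domain such that $f\circ g\circ f^{-1}$ is the restriction of a M\"obius map for every $g\in G$.

\begin{theorem}\label{T: fg}
Let $\Omega$ be any domain in $\Chat$ and let $G$ be a finitely generated group of conformal automorphisms of $\Omega$. Then $(\Omega,G)$ has a circle model.
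\end{theorem}

Thus every planar regular covering of a Riemann surface, branched or not, with finitely generated deck group is the quotient map of a Kleinian group acting on a circle domain. For a base surface of finite type this belongs to Maskit's theory of Koebe groups \cite[Chapter X]{M3}. Maskit \cite{M2} also proved that the automorphisms of any plane domain can be made M\"obius if nothing is asked of the complementary components. Haas \cite{H} obtained related results with pseudocircular boundary components.

Both theorems follow from a criterion that allows infinitely generated groups. Suppose that $G$ acts properly discontinuously on $\Omega$. A \emph{limit end} of $(\Omega,G)$ is an end of $\Omega$ at which the orbit of a point of $\Omega$ accumulates. A \emph{uniformly separating system} in a Riemann surface is a locally finite family, possibly empty, of pairwise disjoint ring domains whose moduli are finite and bounded below by a positive constant. Its \emph{pieces} are the components that remain when the core curves of the rings are removed. The terminology is adapted from \cite[\S5]{Cr}.

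\begin{theorem}\label{T: general}
Let $G$ be a group of conformal automorphisms acting properly discontinuously on a domain $\Omega\subset\Chat$. Suppose that $\Omega$ has a $G$-invariant uniformly separating system such that, for each piece $W$ with stabilizer $G_W$, the pair $(W,G_W)$ has at most countably many limit ends. Then $(\Omega,G)$ has a circle model.
\end{theorem}

There is no condition on the other ends of the pieces. One consequence is a form of Koebe's retrosection theorem for open surfaces.

\begin{corollary}\label{C: Schottky}
Suppose that a Riemann surface $X$ has a uniformly separating system with just one piece, and that this piece is planar. Then $X$ is conformally equivalent to $D/\Gamma$, where $D\subset\Chat$ is a circle domain and $\Gamma$ is a free, purely loxodromic Kleinian group preserving $D$. In particular this holds for every Riemann surface of finite genus.
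\end{corollary}

We have not been able to decide whether finite generation can be dropped altogether from Theorem~\ref{T: fg}.

The paper is arranged as follows. Section~\ref{S: geometric lemma} shows that a conformal map which keeps the large discs of a configuration round distorts the smaller ones by at most a universal amount. Section~\ref{S: convergence} proves the form of Schramm's convergence theorem that we need. The main construction is in \S\ref{S: existence}. There we fill in all but countably many ends in a $G$-invariant way, so that Theorem~\ref{T: HS1} supplies the symmetry. We then reopen the filled discs and use the two preceding sections to control the limit. Theorem~\ref{T: surfaces} is deduced in \S\ref{S: genus}. In \S\ref{S: uncountable} we glue circle models across a uniformly separating system and prove the remaining results.

\section{A geometric lemma}\label{S: geometric lemma}

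We write $B(x,s)$ for an open Euclidean disc. Following Schramm \cite{S}, call a compact set $K\subset\mathbb{C}$ \emph{$\tau$-fat} if
\[
\area\left(K\cap B(x,s)\right)\ge\tau s^2\qquad\text{for all } x\in K,\ 0<s\le\diam K .
\]
Points and closed discs are $\pi/4$-fat.

\begin{lemma}\label{L: fat}
There is an absolute constant $\tau_0\in(0,\pi/4]$ with the following property. Let $Q,B_1,\dots,B_m$ be pairwise disjoint closed discs in a bounded domain $U\subset\mathbb{C}$, where $m\ge0$. Suppose that $Q$ has radius $r$, that $\dist(Q,\partial U)\ge r$, and that each $B_j$ has radius at least $r$. Let
\[
\psi:U\setminus(B_1\cup\dots\cup B_m)\to\mathbb{C}
\]
be a conformal embedding. Suppose that for each $j$ there is a closed disc $B_j'\subset\mathbb{C}$, disjoint from the image of $\psi$, such that $\psi(z)\to\partial B_j'$ as $z\to\partial B_j$. Then $\psi(Q)$ is $\tau_0$-fat.
\end{lemma}

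The discs $B_j$ are allowed to be arbitrarily close to $Q$ and to each other.

\begin{proof}
Fix $z\in Q$. At most one $B_j$ meets $B(z,r/10)$. Otherwise $Q$ and two of the $B_j$ would contain three disjoint closed discs of radius $r$, each meeting $B(z,r/10)$. Their centers would lie within $11r/10$ of $z$. But among any three such points, two are at distance at most $11\sqrt3\,r/10<2r$.

We claim that $\psi$ has a univalent holomorphic continuation to $B(z,r/40)$. We need only consider the case where some $B_j$ meets this disc. Let $\sigma$ and $\sigma'$ be the reflections in $\partial B_j$ and $\partial B_j'$. A point $w\in B_j\cap B(z,r/40)$ is at a distance $t<r/40$ from $\partial B_j$, and $|\sigma(w)-w|\le3t$. Thus $\sigma(w)$ lies in $B(z,r/10)$, which is contained in $U$ and meets no other $B_k$. By Schwarz reflection, $\sigma'\circ\psi\circ\sigma$ continues $\psi$ to $B_j\cap B(z,r/40)$. The new values lie in $B_j'$, which the old values omit, so the continuation is finite and univalent.

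By the Koebe distortion theorem, $|\psi'(w)|\le12|\psi'(z)|$ whenever $z,w\in Q$ and $|w-z|\le r/80$. Let $a$ be the value of $|\psi'|$ at the center of $Q$. Then $a/C\le|\psi'|\le Ca$ on $Q$, with $C=12^{80}$. Take $z\in Q$ and $0<s\le\diam\psi(Q)$, and put $t=s/(Ca)$, so that $t\le2r$. Since $Q$ is convex, $\psi$ maps $Q\cap B(z,t)$ into $B(\psi(z),s)$. The image has area at least
\[
\frac{a^2}{C^2}\cdot\frac{\pi t^2}{4}=\frac{\pi s^2}{4C^4}. \qedhere
\]
\end{proof}

\section{Convergence}\label{S: convergence}

We recall some standard plane topology; proofs can be found in \cite[\S2.1]{OAI}. Collapsing each complementary component of a domain $\Omega\subset\Chat$ to a point gives its end compactification $\Ohat$. This is a topological sphere, in which the ends form a compact totally disconnected set. The preimage in $\Chat$ of a continuum in $\Ohat$ is a continuum. A \emph{Jordan neighborhood} is a component of $\Ohat\setminus J$, where $J$ is a Jordan curve in $\Omega$. Each end has arbitrarily small Jordan neighborhoods. If a compact and relatively open set of ends lies in an open set $V\subset\Ohat$, it can be covered by finitely many Jordan neighborhoods with disjoint closures contained in $V$.

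A conformal embedding $f:\Omega\to\Chat$ extends to a homeomorphism between the end compactifications of $\Omega$ and $f(\Omega)$. For a complementary component $Q$ of $\Omega$, we write $f[Q]$ for the corresponding complementary component of $f(\Omega)$. For a continuum $\gamma\subset\Chat$, the set
\[
f[\gamma]=f(\gamma\cap\Omega)\cup\bigcup_{Q\cap\gamma\ne\emptyset}f[Q]
\]
is again a continuum. If $\gamma$ separates two points of $\Omega$, then $f[\gamma]$ separates their images. Indeed, a path $\beta$ joining the images and missing $f[\gamma]$ would give a continuum $f^{-1}[\beta]$ joining the two points and missing $\gamma$.

When $\infty\in\Omega$, we call $f$ \emph{normalized} if $f(z)=z+O(1/z)$ at $\infty$. Let $\mathcal{F}$ be a finite set of non-singleton complementary components of $\Omega$. We denote by $f_{\mathcal{F}}$ the normalized conformal map of $\Chat\setminus\bigcup\mathcal{F}$ onto a circle domain, given by Koebe's theorem.

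The next lemma is essentially Schramm's cofat uniformization theorem \cite{S}. We need it as a statement about all approximating sequences, so we include a proof by his method.

\begin{lemma}\label{L: convergence}
Let $\Omega$ be a domain containing $\infty$ whose complementary components are all $\tau$-fat, for some $\tau>0$. Let $\mathcal{F}_k$ be finite sets of non-singleton complementary components, such that each non-singleton component belongs to $\mathcal{F}_k$ for all large $k$. Then a subsequence of the maps $f_{\mathcal{F}_k}$ converges locally uniformly on $\Omega$ to a conformal map onto a circle domain.
\end{lemma}

\begin{proof}
Write $f_k=f_{\mathcal{F}_k}$ and $\Omega_k=\Chat\setminus\bigcup\mathcal{F}_k$. The normalized conformal embeddings of $\Omega$ form a compact family, so we may assume that $f_k$ converges on $\Omega$ to such an embedding $f$. Choose $R$ with $\Chat\setminus\Omega\subset B(0,R-1)$. The values omitted by $f_k$ on $\{|z|>R\}$ have modulus at most $2R$. Comparing areas gives
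\begin{equation}\label{E: area}
\int_{\Omega_k\cap B(0,R)}|f_k'|^2\,dA+\sum_{c\in\mathcal{F}_k}(\diam f_k[c])^2\le16R^2 .
\end{equation}

Fix a complementary component $Q$ of $\Omega$. If $Q$ is a point, put $Q_k=f_k(Q)$. Otherwise consider only those $k$ for which $Q\in\mathcal{F}_k$, and put $Q_k=f_k[Q]$. Passing to a further subsequence does not change $f$, so we may assume that $Q_k$ converges to a closed disc or point $Q_\infty$. We will show that $f[Q]=Q_\infty$. Let $N_\epsilon$ denote the closed $\epsilon$-neighborhood of a set.

We claim that for each $x\in Q$ and $\epsilon>0$ there is $s>0$ such that
\begin{equation}\label{E: claim}
f_k(\Omega\cap B(x,s))\subset N_\epsilon(Q_k)\qquad\text{for all }k .
\end{equation}
Choose $s_1<1/2$, with $4s_1<\diam Q$ if $Q$ is not a point. By fatness, only finitely many components have diameter greater than a given positive number. We can therefore choose $s_{j+1}<s_j/4$ inductively so that no component other than $Q$ meets two of the annuli
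\[
A_j=\{s_j\le|z-x|\le2s_j\}.
\]
Let $\gamma_t$ be the circle $|z-x|=t$, and put
\[
\ell_k(t)=\int_{\gamma_t\cap\Omega_k}|f_k'|\,|dz|+\sum_{\substack{c\in\mathcal{F}_k\setminus\{Q\}\\ c\cap\gamma_t\ne\emptyset}}\diam f_k[c].
\]

Given $k$ and an integer $n$, there is some $j\le n$ for which $A_j\cap\Omega_k$ and the components $c\ne Q$ meeting $A_j$ contribute at most $16R^2/n$ to \eqref{E: area}. For such a component $c$, let $w(c)$ be the length of the set of $t\in[s_j,2s_j]$ for which $\gamma_t$ meets $c$. Then $w(c)\le\min(s_j,\diam c)$. Fatness, applied at a point of $c\cap A_j$, gives $\area(c\cap B(x,3s_j))\ge\tau w(c)^2$. Hence $\sum w(c)^2\le9\pi s_j^2/\tau$. By the Cauchy--Schwarz inequality,
\[
\frac1{s_j}\int_{s_j}^{2s_j}\ell_k(t)\,dt\le\left(3\pi+\frac{9\pi}{\tau}\right)^{1/2}\frac{4R}{\sqrt n}.
\]
Fix $n$ so that the right-hand side is less than $\epsilon$, and put $s=s_n$. For every $k$ we then have $\ell_k(t)\le\epsilon$ for some $t\in[s,2s_1]$.

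Form the continuum $f_k[\gamma_t]$ using the map $f_k$ on $\Omega_k$. It separates $f_k(\Omega_k\cap B(x,s))$ from $\infty$, so this set lies in its convex hull. Suppose first that $Q$ is not a point. Then $\gamma_t$ meets $Q$. The function $\dist(\cdot,Q_k)$ maps $f_k[\gamma_t]$ onto an interval containing $0$. Since the function is $1$-Lipschitz, the interval has measure at most $\ell_k(t)$. So $f_k[\gamma_t]$ lies in the convex set $N_\epsilon(Q_k)$. Suppose instead that $Q=\{x\}$. The same argument, using the distance from any point of $f_k[\gamma_t]$, shows that $\diam f_k[\gamma_t]\le\epsilon$, and the convex hull contains $f_k(x)$. This proves \eqref{E: claim} in both cases.

By \eqref{E: claim}, $Q$ has a neighborhood $V$ with $f(\Omega\cap V)\subset N_\epsilon(Q_\infty)$. Take a Jordan curve $J\subset\Omega\cap V$ surrounding $Q$. Then $f(J)$ surrounds $f[Q]$, so $f[Q]\subset N_\epsilon(Q_\infty)$. Hence $f[Q]\subset Q_\infty$.

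Conversely, let $J\subset\Omega$ be any Jordan curve surrounding $Q$. Then $f_k(J)$ surrounds $Q_k$, so $Q_\infty$ lies in the closed Jordan domain bounded by $f(J)$. The intersection of these domains is $f[Q]$.
\end{proof}

\section{Existence}\label{S: existence}

In this section $G$ is a group of conformal automorphisms acting properly discontinuously on a domain $\Omega\subset\Chat$. In particular $G$ is countable. It acts on $\Ohat$ by orientation-preserving homeomorphisms. Let $\Lambda$ be the set of limit ends.

\begin{lemma}\label{L: proper}
The set $\Lambda$ is closed and $G$-invariant, and $G$ acts properly discontinuously on $\Ohat\setminus\Lambda$.
\end{lemma}

\begin{proof}
Suppose that $g_k\in G$ are distinct and that $g_kx\to a$ for some $x\in\Omega$. Then $a$ is an end. Let $L\subset\Omega$ be a compact connected set containing $x$, and let $U$ be a Jordan neighborhood of $a$. For large $k$ the set $g_kL$ misses $\partial U$, so it lies in $U$. Thus all orbits in $\Omega$ have the same accumulation set $\Lambda$, which is therefore closed and invariant.

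Now suppose that $K\subset\Ohat\setminus\Lambda$ is compact and that $g_kK$ meets $K$ for distinct elements $g_k$. We may assume that $g_kx\to a$ and $g_k^{-1}x\to a'$. Choose Jordan neighborhoods $U$ of $a$ and $U'$ of $a'$ that miss $K\cup\{x\}$. For large $k$ we have $g_k(\partial U')\subset U$ and $x\in g_kU'$. The connected set $\Ohat\setminus U$ then lies in $g_kU'$. So $K\subset g_kU'$, and this set misses $g_kK$, a contradiction.
\end{proof}

\begin{proposition}\label{P: countable}
If $\Lambda$ is at most countable, then $(\Omega,G)$ has a circle model.
\end{proposition}

\begin{proof}
By Theorem~\ref{T: OAI} we may assume that $\Omega$ is a circle domain containing $\infty$. The elements of $G$ need not be M\"obius, and they may carry point components to discs. We use this circle domain only as a source of local charts.

\smallskip\noindent\emph{Step 1: choosing the charts.}
Let $T$ be the set of ends outside $\Lambda$ with trivial stabilizer. All but countably many ends belong to $T$. To see this, note that ends outside $\Lambda$ have finite stabilizers, by Lemma~\ref{L: proper}. By Ker\'ekj\'art\'o's theorem \cite{CK}, a nontrivial orientation-preserving homeomorphism of the sphere of finite order has just two fixed points.

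By Lemma~\ref{L: proper}, each end in $T$ has a Jordan neighborhood whose closure misses $\Lambda$, misses the orbit of $\infty$, and misses its own images under the nontrivial elements of $G$. Cover $T$ by countably many such neighborhoods $N_1,N_2,\dots$, and put
\[
V_k=N_k\setminus\bigcup_{j<k}\bigcup_{g\in G}g\overline{N_j}.
\]
Only finitely many of the sets removed here meet $\overline{N_k}$. So $V_k$ is open, its boundary lies in $\Omega$, and the ends in $V_k$ form a compact set. Cover these ends by finitely many Jordan neighborhoods with disjoint closures in $V_k$, each containing an end. Doing this for all $k$, we obtain a countable family of Jordan neighborhoods $U_i$, $i\in I$. The sets $gU_i$, for $(g,i)\in G\times I$, have pairwise disjoint closures, cover $T$, and do not contain $\infty$.

Let $\Delta_i\subset\mathbb{C}$ be the bounded Jordan domain with boundary $\partial U_i$. The set $C_i=\Delta_i\setminus\Omega$ is compact, and its components are points and round discs. Put $\delta_i=\dist(C_i,\partial\Delta_i)>0$.

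\smallskip\noindent\emph{Step 2: an invariant filling.}
For each $(g,i)\in G\times I$ take a copy $\{g\}\times\Delta_i$ of $\Delta_i$. Attach it to $\Omega$ by identifying $(g,z)$ with $g(z)$ for $z\in\Delta_i\cap\Omega$. Call the resulting space $P$. Different copies are disjoint open subsets of $P$. An added point $(g,z)$ has the neighborhood $\{g\}\times(\Delta_i\setminus g^{-1}K)$ disjoint from any given compact set $K\subset\Omega$. So $P$ is Hausdorff, and it is a Riemann surface. The action of $G$ extends conformally to $P$ by $h(g,z)=(hg,z)$.

The union of $\Omega$ with finitely many of the copies is planar. Indeed, it is an open subset of a sphere, obtained from $\Chat$ by replacing finitely many disjoint closed Jordan domains by others. Hence $P$ is planar, and so it is conformally equivalent to a domain in $\Chat$.

For $n\ge1$, form $P_n$ from $P$ by removing, in every copy of every $\Delta_i$, the discs of $C_i$ of radius at least $\delta_i/n$. Only finitely many discs are removed from each copy. So the $P_n$ are connected, open and $G$-invariant, and
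\[
P_1\supset P_2\supset\dots\supset\Omega .
\]

Let $\psi:P_n\to\Chat$ be any conformal embedding, and let $Q$ be a component of $C_i$ that has not been removed. Then $\{g\}\times Q$ is the intersection of a nested sequence of closed Jordan domains in $P_n$ with boundaries in $\Omega$. It follows that $\psi(\{g\}\times Q)$ is a complementary component of $\psi(\Omega)$, namely the one corresponding to the end $gQ$. The complement of $\psi(P_n)$ is the union of the other complementary components of $\psi(\Omega)$, so these are exactly its components. They correspond to ends outside $T$ or to removed discs. Therefore \emph{each $P_n$ has at most countably many ends}.

\smallskip\noindent\emph{Step 3: uniform fatness.}
By Theorem~\ref{T: HS1} we can identify $P_1$ with a circle domain in $\Chat$, so that the point $\infty\in\Omega$ remains at $\infty$. From now on we regard $\Omega$ and the $P_n$ as subdomains of this circle domain. We claim that every complementary component of $\Omega$ is now $\tau_0$-fat.

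This is clear for points and for complementary components of $P_1$. By Step~2, any other component has the form $\psi(Q)$. Here $Q$ is a disc of some $C_i$, of radius $r<\delta_i$, and
\[
\psi:\Delta_i\setminus(B_1\cup\dots\cup B_m)\to P_1,\qquad z\mapsto(g,z),
\]
where the $B_j$ are the discs of $C_i$ of radius at least $\delta_i$. The map $\psi$ omits $\infty$. As $z\to\partial B_j$, the point $\psi(z)$ leaves every compact subset of $P_1$. The cluster set is connected, so it lies in a single complementary component $B_j'$ of $P_1$. If $B_j'$ were a point, $\psi$ would have constant boundary values on a circle and would be constant. So $B_j'$ is a disc. Finally $\dist(Q,\partial\Delta_i)\ge\delta_i>r$. Lemma~\ref{L: fat} now proves the claim.

\smallskip\noindent\emph{Step 4: reopening the discs.}
List the non-singleton complementary components of $\Omega$ as $Q_1,Q_2,\dots$. By Step~2, every complementary component of $P_n$ is one of $\Omega$, and each $Q_j$ is a complementary component of $P_n$ for all large $n$. Let $K_n$ be an exhaustion of $\Omega$ by compact sets.

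Apply Lemma~\ref{L: convergence} to $P_n$. It gives a conformal map $h_n$ of $P_n$ onto a circle domain, and a finite set $\mathcal{F}_n$ of non-singleton complementary components of $P_n$, with two properties. The set $\mathcal{F}_n$ contains those of $Q_1,\dots,Q_n$ that lie outside $P_n$. The spherical distance between $f_{\mathcal{F}_n}$ and $h_n$ is less than $1/n$ on $K_n$.

Now apply Lemma~\ref{L: convergence} to $\Omega$ and the sets $\mathcal{F}_n$. A subsequence of the $f_{\mathcal{F}_n}$ converges to a conformal map $f$ of $\Omega$ onto a circle domain. The same subsequence of the $h_n$ converges to $f$ as well.

Let $g\in G$. Then $h_n\circ g\circ h_n^{-1}$ is a conformal automorphism of a circle domain with at most countably many complementary components. By Theorem~\ref{T: HS1} it is M\"obius. So for distinct $z_1,\dots,z_4\in\Omega$, the points $h_n(gz_j)$ have the same cross-ratio as the points $h_n(z_j)$. In the limit we find that $f\circ g\circ f^{-1}$ preserves cross-ratios, so it is M\"obius.
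\end{proof}

\section{The case of arbitrary genus}\label{S: genus}

We prove a more flexible form of Theorem~\ref{T: surfaces}, in which one may choose the ends to be filled.

\begin{theorem}\label{T: relative}
Let $X$ be a Riemann surface and let $O$ be an open set of planar ends of $X$. Let $G\le\Aut(X)$ preserve $O$ and act properly discontinuously on $\Sigma=X\cup O$. Then there is a conformal embedding of $X$ onto a circle domain in a Riemann surface $S$, filling $O$, such that $\pi_1(S)\cong\pi_1(\Sigma)$ and every element of $G$ extends to a conformal automorphism of $S$.
\end{theorem}

\begin{proof}
If $\Sigma$ is a sphere then $G$ is finite, and Proposition~\ref{P: countable} gives the result with $S=\Chat$. Otherwise the topological universal cover $\widetilde\Sigma$ is a plane. Let $\Gamma$ be its deck group, and let $\Omega\subset\widetilde\Sigma$ be the preimage of $X$. The complement of $\Omega$ in the sphere $\widetilde\Sigma\cup\{\ast\}$ is compact and totally disconnected. So $\Omega$ is a connected planar Riemann surface, which we may regard as a domain in $\Chat$, and $\Ohat=\widetilde\Sigma\cup\{\ast\}$.

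Let $\widetilde G$ be the group of all lifts of elements of $G$. It contains $\Gamma$ as a normal subgroup. It acts conformally on $\Omega$ and properly discontinuously on $\widetilde\Sigma$, so its only possible limit end is $\ast$. By Proposition~\ref{P: countable} we may assume that $\Omega$ is a circle domain and that $\widetilde G$ consists of M\"obius maps.

Let $\mathcal{U}$ be the complement of the disc or point that represents $\ast$. After a M\"obius change of coordinate, $\mathcal{U}$ is $\mathbb{D}$ or $\mathbb{C}$. It is invariant under $\widetilde G$. The collapsing map $\mathcal{U}\to\widetilde\Sigma$ is continuous, proper and equivariant, so $\Gamma$ acts freely and properly discontinuously on $\mathcal{U}$. Put $S=\mathcal{U}/\Gamma$. Then $X=\Omega/\Gamma$ is a subdomain of $S$, and $G=\widetilde G/\Gamma$ acts conformally on $S$.

The collapsing map descends to a proper map of $S$ onto $\Sigma$. Its fibers are connected and $O$ is totally disconnected, so the fibers over $O$ are the components of $S\setminus X$. Each of them is the projection of a point, or of a compact round disc in $\mathcal{U}$ that is disjoint from its other $\Gamma$-translates. Such a disc is a ball in the hyperbolic or Euclidean metric of $\mathcal{U}$, and it projects to a closed geometric disc in $S$.
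\end{proof}

\begin{proof}[Proof of Theorem~\ref{T: surfaces}]
Let $O$ be the set of all planar ends. The first assertion is Theorem~\ref{T: relative} with $G$ trivial. If $X$ has finite genus then $\Sigma$ is compact and has the same genus, and hence so does $S$.

Suppose that $X$ is not planar. If $O$ is empty we take $S=X$. Otherwise $\pi_1(X)$ is non-abelian, so $\Aut(X)$ acts properly discontinuously on $X$. We show that it does so on $\Sigma$ too. Every point of $\Sigma$ is interior to a closed topological disc with boundary in $X$. Let $U$ and $V$ be two such discs. Choose a compact connected subsurface $L\subset X$ of positive genus containing $\partial U$ and $\partial V$. For all but finitely many $g\in\Aut(X)$ we have $gL\cap L=\emptyset$.

Take such a $g$. The set $gL$ misses $\partial V$, and it cannot lie in $V$ because it has positive genus. So $gL\cap V=\emptyset$. In the same way $L\cap gU=\emptyset$. Thus the connected set $V$ misses $\partial(gU)$, and its boundary lies outside $gU$. Hence $V\cap gU=\emptyset$, as required.

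We may therefore take $G=\Aut(X)$ in Theorem~\ref{T: relative}. The surface $S$ is not planar, so it is hyperbolic or a torus, and its conformal automorphisms are isometries.
\end{proof}

\section{The case of uncountably many limit ends}\label{S: uncountable}

\subsection{Uniform separation}

We glue circle models of the pieces together by M\"obius maps, and then correct the conformal structure. The distortion estimate for the gluing follows Crane \cite[\S2]{Cr}. To make it equivariant we normalize with the conformal barycenter of Douady and Earle \cite{DE}. The correction is Sibner's reflection argument \cite{Si}.

\begin{proof}[Proof of Theorem~\ref{T: general}]
By Proposition~\ref{P: countable}, each pair $(W,G_W)$ has a circle model. Choose one for a single piece in each $G$-orbit, and transport it to the other pieces of that orbit. We obtain conformal maps $f_W$ of the pieces onto circle domains such that $f_{gW}\circ g\circ f_W^{-1}$ is M\"obius for all $g$ and $W$.

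There is $a>0$ such that each ring of the system contains a closed concentric subring $\{e^{-a}\le|\zeta|\le e^a\}$, with core $|\zeta|=1$. Let $\alpha$ be a core on the boundary of a piece $W$. Choose the coordinate $\zeta$ so that $W$ lies on the side $|\zeta|>1$. This determines $\zeta$ up to rotation. As in Step~3 above, the complementary component of $f_W(W)$ corresponding to $\alpha$ is a disc.

Compose $f_W$ with a M\"obius map so that this disc becomes $\overline{\mathbb{D}}$ and the image of $\{1<|\zeta|<e^a\}$ omits $\infty$. By reflection we obtain a univalent holomorphic map $u_0$ on $\{e^{-a}<|\zeta|<e^a\}$ that preserves the unit circle. The mean of $|u_0'|$ on the circle is $1$. So the Koebe distortion theorem gives $1/C\le|u_0'|\le C$ there, where $C$ depends only on $a$.

Let $\nu$ be the image of $d\theta/2\pi$ under $u_0$. By \cite{DE} there is a unique $b\in\mathbb{D}$ with
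\[
\int\frac{z-b}{1-\bar bz}\,d\nu(z)=0 .
\]
Since $\nu\le C\,d\theta/2\pi$, we have
\[
|b|=\left|\int\frac{z(1-|b|^2)}{1-\bar bz}\,d\nu(z)\right|\le C\left(1-|b|^2\right)^{1/2}.
\]
So $|b|$ is bounded away from $1$ in terms of $a$. It follows that there is a unique M\"obius map $M$, taking the complementary disc at $\alpha$ to $\overline{\mathbb{D}}$, such that the boundary values of $M\circ f_W$ can be written $e^{i\theta}\mapsto e^{iv(\theta)}$ with $v$ continuous and
\[
\int_0^{2\pi}e^{iv(\theta)}\,d\theta=0,\qquad\int_0^{2\pi}\left(v(\theta)-\theta\right)d\theta=0 .
\]
Moreover $|v(\theta)-\theta|\le2\pi$, and $v'$ lies between positive bounds that depend only on $a$. Hence
\[
e^{t+i\theta}\mapsto\exp\left(t+i\left(1-\frac ta\right)v(\theta)+i\,\frac ta\,\theta\right),\qquad0\le t\le a,
\]
is a $K$-quasiconformal homeomorphism of the half-ring, where $K$ depends only on $a$. It is the identity on $|\zeta|=e^a$. As a map of the half-ring, it is unchanged if we rotate the coordinate $\zeta$ or compose $f_W$ with a M\"obius map.

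Let $q_W$ be the inverse of this map on each half-ring in $W$, and the identity on the rest of $W$. By the last remark, $q_{gW}=g\circ q_W\circ g^{-1}$. The map $F_W=f_W\circ q_W$ is $K$-quasiconformal. On each core bounding $W$, it is the restriction of a M\"obius function of $\zeta$.

Each core separates $\Omega$, so the pieces and cores are the vertices and edges of a tree. Starting from a root piece $W_0$, we can therefore compose the maps $F_W$ with M\"obius maps so that they agree on every core. They then define a continuous map $F:\Omega\to\Chat$. The two pieces adjacent to a core $\alpha$ are mapped to opposite sides of the circle $F(\alpha)$. By induction along the tree, so are the two components of $\Omega\setminus\alpha$. Thus $F$ is a $K$-quasiconformal homeomorphism onto a domain $D$.

For $g\in G$, the map $F\circ g\circ F^{-1}$ is M\"obius on each $F(W)$. The M\"obius maps for adjacent pieces agree on a circle, so they are equal. Hence $\Gamma=FGF^{-1}$ is a M\"obius group.

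We check that $D$ is a circle domain. A point $z\notin D$ lies in a complementary component of $F(W_0)$. If that component is not bounded by the image of a core, then it misses $D$, so it is the component of $\Chat\setminus D$ containing $z$. Otherwise we cross the core to the next piece and repeat the argument. If this never stops, $z$ lies in a nested sequence of closed discs bounded by circles in $D$. The image of each piece or core lies outside all but finitely many of them. Their intersection is therefore the component of $\Chat\setminus D$ containing $z$. In every case this component is a disc or a point.

Let $\mu$ be the Beltrami coefficient of $F^{-1}$ on $D$. It is $\Gamma$-invariant, since $G$ acts conformally. Let $\mathcal{R}$ be the group generated by the reflections in the boundary circles of $D$. The images of $D$ under $\mathcal{R}$ are pairwise disjoint. Extend $\mu$ to their union so that it is $\mathcal{R}$-invariant, and by zero elsewhere. The extension is also $\Gamma$-invariant, because $\Gamma$ normalizes $\mathcal{R}$.

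By the measurable Riemann mapping theorem there is a quasiconformal homeomorphism $w$ of $\Chat$ with coefficient $\mu$. It conjugates $\Gamma$ to a M\"obius group. It conjugates each generating reflection to an anticonformal involution with fixed points, which is again the reflection in a circle. So $w(D)$ is a circle domain. The map $w\circ F$ is conformal, and it is the required circle model.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C: Schottky}]
Let $G$ be the free group with one generator for each core curve. Cut $X$ along the cores, and glue copies of the resulting planar surface according to the Cayley tree of $G$. This gives a planar regular covering $\Omega\to X$ with deck group $G$. The rings lift to a uniformly separating system whose pieces have trivial stabilizers, so Theorem~\ref{T: general} applies. A nontrivial element of $G$ translates the tree along an axis. The corresponding M\"obius map takes a closed Jordan domain, bounded by a lifted core, into its own interior, so it is loxodromic.
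\end{proof}

\subsection{Finitely generated groups}

We use three classical results.
\begin{enumerate}
\item Every domain in $\Chat$ is conformally equivalent to a domain all of whose conformal automorphisms are M\"obius (Maskit \cite{M2}).
\item The quotient of the set of discontinuity of a finitely generated non-elementary Kleinian group is a finite union of surfaces of finite type, with finitely many branch points (Ahlfors \cite{A}).
\item Let $\widetilde Y\to Y$ be a regular covering, with $\widetilde Y$ planar and $Y$ an orientable surface of finite topological type. Then $\pi_1(\widetilde Y)$ is the normal closure in $\pi_1(Y)$ of powers of finitely many disjoint simple loops (Maskit's planarity theorem \cite{M1}).
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{T: fg}]
By Theorem~\ref{T: HS1} we may assume that $\Omega$ has uncountably many ends. Then $G$ acts properly discontinuously, and by (1) we may assume that it is a Kleinian group. If it is elementary, there are at most two limit ends and Proposition~\ref{P: countable} applies. Suppose that it is not elementary.

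Let $\Delta$ be the component of the set of discontinuity that contains $\Omega$. It is $G$-invariant. Remove the fixed points of nontrivial elements from $\Delta$ and $\Omega$, to obtain domains $\Delta^*$ and $\Omega^*$. By (2), $S=\Delta^*/G$ has finite topological type. It contains the connected open set $X=\Omega^*/G$.

We claim that there is a compact connected subsurface $Y\subset X$ such that $\pi_1(Y)$ and $\pi_1(X)$ have the same image in $\pi_1(S)$. Exhaust $X$ by compact connected subsurfaces $Y_n$. Form $Y_n^+$ by adding to $Y_n$ the components of its complement in $S$ whose closures are compact discs. This does not change the image of the fundamental group. The image of $\pi_1(X)$ surjects onto $G$, so for large $n$ the surface $Y_n$ lies in no disc of $S$. From then on, the Euler characteristic of $Y_n^+$ is non-increasing and is at least that of $S$. The genus of $Y_n^+$ is non-decreasing and bounded. Once both are constant, $Y_{n+1}^+$ is obtained from $Y_n^+$ by adding collars. This proves the claim.

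The preimage $\widetilde Y\subset\Omega^*$ of the interior of $Y$ is connected, since $\pi_1(Y)$ surjects onto $G$. Apply (3) to it, and take disjoint relatively compact annular neighborhoods of the resulting loops. Their preimages form a $G$-invariant uniformly separating system in $\Omega$, because only finitely many moduli occur. The core curves generate the first homology of $\widetilde Y$. By the choice of $Y$, every closed curve in $\Omega^*$ is homotopic in $\Delta^*$ to a closed curve in $\widetilde Y$. It is therefore homologous in $\Delta^*$ to an integer combination of cores.

Let $W$ be a piece, and suppose that a $G_W$-orbit in $W$ accumulates at two points $\xi,\xi'\in\Chat$. These points lie in $\overline W$ and outside $\Delta$, so no core separates them. Hence every closed curve in $\Omega^*$ is null-homologous in $\Chat\setminus\{\xi,\xi'\}$. Since $\Omega\setminus\Omega^*$ is discrete in $\Omega$, no Jordan curve in $\Omega$ separates $\xi$ from $\xi'$. So $\xi$ and $\xi'$ lie in the same complementary component of $\Omega$, and therefore in the same complementary component of $W$. Thus $(W,G_W)$ has at most one limit end, and Theorem~\ref{T: general} gives a circle model.
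\end{proof}

The case left open is that of an infinitely generated group with uncountably many limit ends and no suitable separating system. The construction of \S\ref{S: existence} does not apply to those ends, because a limit end has no neighborhood that is disjoint from its translates.

\begin{thebibliography}{99}
\bibitem{A} L.~V.~Ahlfors, \emph{Finitely generated Kleinian groups}, Amer. J. Math. \textbf{86} (1964), 413--429.
\bibitem{CK} A.~Constantin and B.~Kolev, \emph{The theorem of Ker\'ekj\'art\'o on periodic homeomorphisms of the disc and the sphere}, Enseign. Math. (2) \textbf{40} (1994), 193--204.
\bibitem{Cr} E.~Crane, \emph{Intrinsic circle domains}, Conform. Geom. Dyn. \textbf{18} (2014), 65--84; arXiv:1303.6930.
\bibitem{DE} A.~Douady and C.~J.~Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. \textbf{157} (1986), 23--48.
\bibitem{H} A.~Haas, \emph{Linearization and mappings onto pseudocircle domains}, Trans. Amer. Math. Soc. \textbf{282} (1984), 415--429.
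\bibitem{HS} Z.-X.~He and O.~Schramm, \emph{Fixed points, Koebe uniformization and circle packings}, Ann. of Math. (2) \textbf{137} (1993), 369--406.
\bibitem{HS2} Z.-X.~He and O.~Schramm, \emph{Koebe uniformization for ``almost circle domains''}, Amer. J. Math. \textbf{117} (1995), 653--667.
\bibitem{M1} B.~Maskit, \emph{A theorem on planar covering surfaces with applications to $3$-manifolds}, Ann. of Math. (2) \textbf{81} (1965), 341--355.
\bibitem{M2} B.~Maskit, \emph{The conformal group of a plane domain}, Amer. J. Math. \textbf{90} (1968), 718--722.
\bibitem{M3} B.~Maskit, \emph{Kleinian groups}, Grundlehren Math. Wiss. 287, Springer, 1988.
\bibitem{N} D.~Ntalampekos, \emph{Uniformization problems in the plane: A survey}, arXiv:2603.15098 (2026).
\bibitem{NY} D.~Ntalampekos and M.~Younsi, \emph{Conformal rigidity: progress and challenges}, arXiv:2610.00560 (2026).
\bibitem{OAI} OpenAI, \emph{Koebe's circle-domain conjecture}, preprint, 23 September 2026, \texttt{github.com/openai/math}.
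\bibitem{S} O.~Schramm, \emph{Transboundary extremal length}, J. Anal. Math. \textbf{66} (1995), 307--329.
\bibitem{Si} R.~J.~Sibner, \emph{Remarks on the Koebe Kreisnormierungsproblem}, Comment. Math. Helv. \textbf{43} (1968), 289--295.
\end{thebibliography}

\end{document}
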